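# Reed–Muller Codes, Sphere Covering, and Rényi Resolvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how evenly Reed–Muller (RM) codes fill the Hamming space. We first determine their covering radius at constant rates. Over every finite field it meets the sphere-covering bound asymptotically, and so does each generalized covering radius. For example, every Boolean function of $m$ variables agrees with some $\mathbb F_2$-polynomial of degree at most $m/2$ on a fraction $0.8899\ldots-o(1)$ of its inputs, and this constant is optimal. We then turn to Rényi resolvability for the binary symmetric channel, whose optimal normalized divergences were found by Yu for all orders in $\mathbb R\cup\{\pm\infty\}$ using random codes. We show that RM codes attain these optima at every order and every rate. The new cases are the negative orders and the orders in $(1,2)$. As a consequence, RM codes are asymptotically extremal for $q$-stability and for the anti-contractivity inequalities. The proofs rest on a worst-case to average-case reduction for covering by RM codes, and on an inequality between Rényi and Shannon resolvability that holds for every binary linear code.

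## I. Introduction

### A. Rényi Resolvability

Choose a word uniformly from a code $C\subseteq\{0,1\}^n$ and send it through the binary symmetric channel (BSC) with crossover probability $\epsilon\in(0,1/2)$. Denote the output distribution by $Q_{C,\epsilon}$. The *resolvability problem* asks how close $Q_{C,\epsilon}$ can be to the uniform distribution $U$ when the rate $\frac1n\log|C|$ is fixed. We measure closeness by the Rényi divergence

$$D_q(Q\|P):=\frac1{q-1}\log\sum_y Q(y)^qP(y)^{1-q},$$

extended by continuity to $q\in\{0,1,\pm\infty\}$, with $D:=D_1$. Since $D_q(Q\|P)=\frac q{1-q}D_{1-q}(P\|Q)$, the negative orders are equivalent to the reversed divergences of orders above one.

The case $q=1$ goes back to Wyner [1] and Han and Verdú [2]. Yu and Tan [3] treated $q\in(0,2]\cup\{\infty\}$. Samorodnitsky [4] and Pathegama and Barg [5] treated larger orders for the BSC. Yu [6] found the optimal normalized divergence for all orders, all rates and all finite channels, and derived from it sharp $q$-stability bounds and anti-contractivity inequalities.

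The codes in [6] are random, and their analysis controls the number of codewords near *every* output. Control of typical outputs is not enough, because orders outside $[0,1]$ are sensitive to exponentially rare ones. We ask whether a classical algebraic family can replace the random codes.

### B. Reed–Muller Codes

The code $\mathrm{RM}(r,m)$ over a finite field $\mathbb F$ consists of the functions $\mathbb F^m\to\mathbb F$ given by polynomials of total degree at most $r$. Kudekar *et al.* [7] proved that binary RM codes achieve capacity on the erasure channel. For general binary symmetric channels, Reeves and Pfister [8] proved this under bit error and Abbe and Sandon [9] under block error. See [10]–[12] for larger alphabets, shorter proofs and channels with memory. These theorems concern typical noise, and they yield optimal normalized resolvability for $q\in(0,1]$.

For integer $q\ge2$ and $q=\infty$, an inequality of Samorodnitsky [13] compares the BSC with an erasure channel. It shows that RM codes are optimal at those orders [4], [5]. Abawonse, Hązła and O'Donnell [14] extended the inequality to real $q\ge2$. This route does not reach $q\in(1,2)$, where the underlying one-dimensional inequality fails for small $\epsilon$. It also gives no sharp result for negative orders.

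### C. Covering Radius

The order $-\infty$ contains a classical problem. The *covering radius* of a code is the largest distance from a word to the code. Making $\min_yQ_{C,\epsilon}(y)$ exponentially as large as possible, at rates up to capacity, amounts to making this radius as small as possible. For a binary code of rate $R$, the sphere-covering bound says that the normalized radius is at least $\delta(R):=H^{-1}(1-R)$. Random linear codes and direct sums of short good codes approach this bound [15].

For RM codes, the covering radius measures how well an *arbitrary* function can be approximated by a polynomial of given degree. In cryptography it is the maximal $r$-th order nonlinearity. It has been studied since Rothaus's work on bent functions [16]; see Cohen and Litsyn [17], Carlet and Mesnager [18], and [15, Ch. 9]. Elimelech, Firer and Schwartz [19] introduced generalized covering radii, which were bounded for RM codes in [20].

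At constant rates the known bounds are far apart. The recursion used in [17] gives the upper bound $(1-R)/2+o(1)$. The capacity theorems imply that a *typical* word is within $\delta(R)+o(1)$ of the code. Writing an arbitrary word as a sum of two typical ones then gives $2\delta(R)+o(1)$. At $R=1/2$ these bounds are $0.25$ and $0.22$, while $\delta(1/2)\approx0.11$. To our knowledge, the asymptotic covering radius was not known at any rate in $(0,1)$.

### D. Main Contributions

1. We prove that RM codes of constant rate meet the sphere-covering bound, over every finite field and for every generalized covering radius (Theorem 1).
2. We prove that binary RM codes attain the optimal normalized Rényi divergences of [6] on the BSC, at every order and every rate (Theorem 3). They are therefore explicit extremizers for $q$-stability and anti-contractivity (Corollary 3).
3. The covering result comes from a finite-length inequality that bounds the worst-case distance to an RM code by average distances to shorter RM codes (Theorem 2).
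4. The orders in $(1,2)$ come from a dimension-free inequality valid for every binary linear code. It bounds the Rényi divergence at one noise level by the relative entropy at another (Theorem 4).

### E. Structure of the Paper

Sections II–IV state the results on covering, resolvability and anti-contractivity. Section V lists open problems. All proofs are in the appendices, beginning with the lemmas in Appendix A.

### F. Notation

We write $\log$ for the base-2 logarithm and $\ln$ for the natural one. For $a\in[0,1]$, $H(a)$ and $D(a\|\epsilon)$ are the binary entropy and relative entropy, and $H_q(a):=\frac1{1-q}\log(a^q+(1-a)^q)$. For a random variable $V$, $H(V)$ and $H_q(V)$ are its Shannon and Rényi entropies. We set $q':=q/(q-1)$ and $[x]^+:=\max\{x,0\}$.

Fix a field $\mathbb F$ with $b$ elements and an integer $t\ge1$. Let $\mathbb A:=\mathbb F^t$ and $A:=b^t$. Let $\mathrm{RM}_t(r,m)$ be the space of functions $\mathbb F^m\to\mathbb A$ whose $t$ components lie in $\mathrm{RM}(r,m)$. It is $\{0\}$ for $r<0$. Its length is $n=b^m$, and it has $A^{nR(r,m)}$ elements, where

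$$R(r,m):=\mathbb P(S_m\le r)$$

and $S_m$ is a sum of $m$ independent uniform variables on $\{0,\dots,b-1\}$. Since $\max_j\mathbb P(S_m=j)\le K_0/\sqrt m$ for a constant $K_0$,

$$0\le R(r+1,m)-R(r,m)\le\frac{K_0}{\sqrt m},\qquad 0\le R(r,m)-R(r,m+1)\le\frac{bK_0}{\sqrt m}.\tag{1}$$

In particular, every $R\in(0,1)$ is the limit of the rates of some sequence $\mathrm{RM}(r_m,m)$.

The function

$$c_A(\epsilon):=1-\frac{H(\epsilon)+\epsilon\log(A-1)}{\log A}$$

decreases from $1$ to $0$ on $[0,1-1/A]$. Let $\delta_A$ be its inverse, extended by $\delta_A(x):=1-1/A$ for $x<0$. Thus $\delta_2=\delta$.

## II. Covering Radius

Let $\operatorname{dist}$ denote the normalized Hamming distance over the alphabet $\mathbb A$. Define

$$\operatorname{cov}_t(r,m):=\max_y\operatorname{dist}(y,\mathrm{RM}_t(r,m)),\qquad \operatorname{avg}_t(r,m):=\mathbb E\operatorname{dist}(Y,\mathrm{RM}_t(r,m)),$$

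where $Y$ is a uniformly random function $\mathbb F^m\to\mathbb A$. Then $n\operatorname{cov}_1$ is the usual covering radius, and $n\operatorname{cov}_t$ is the $t$-th generalized covering radius of [19].

### A. Asymptotics

The following theorem is proved in Appendix C.

**Theorem 1 (Covering Radius).** *Fix $\mathbb F$ and $t$.*

1. *For each $\gamma\in(0,1/2)$ there is a constant $K$ such that, whenever $m\ge2$ and $R(r,m)\in[\gamma,1-\gamma]$,*
$$\delta_A(R(r,m))\le\operatorname{cov}_t(r,m)\le\delta_A(R(r,m))+K\frac{\log m}{\sqrt m}.$$
2. *As $m\to\infty$, $\operatorname{cov}_t(r,m)-\delta_A(R(r,m))\to0$ uniformly in $r\ge0$.*

### B. From the Average Case to the Worst Case

The main step toward Theorem 1 is the next inequality, proved in Appendix B.

**Theorem 2 (Reduction).** *For all $r\ge0$ and $0\le k\le m$,*

$$\operatorname{cov}_t(r,m)\le\mathbb E\big[\operatorname{avg}_t(r-1-S_k,\,m-k)\big]+1-R(r,m-k).\tag{2}$$

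*Remark 1.* We use (2) with $\sqrt m\ll k\ll m$. The condition $k\gg\sqrt m$ makes $R(r,m-k)$ close to one. The condition $k\ll m$ makes the random rate $R(r-1-S_k,m-k)$ concentrate at $R(r,m)$.

*Remark 2.* The proof splits a word into $b^k$ blocks and quantizes them one after another, as in the recursion of [17] and in polar source coding [21]. The new point is that a dither drawn from the code itself makes each block look almost uniformly random, whatever the word is. The dither costs one unit of degree, which is a rate of $O(m^{-1/2})$.

### C. Binary Example

Theorem 1 and the central limit theorem give the following. Here $\Phi$ is the standard normal distribution function.

**Corollary 1 (Approximation by Polynomials).** *Let $r=\frac m2+\frac a2\sqrt m+o(\sqrt m)$. Then*

$$\lim_{m\to\infty}\ \max_{f:\mathbb F_2^m\to\mathbb F_2}\ \min_{\deg g\le r}\mathbb P_x\big(f(x)\ne g(x)\big)=H^{-1}(1-\Phi(a)).$$

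*For $r=\lfloor m/2\rfloor$ the limit is $H^{-1}(1/2)=0.1100\ldots$*

## III. Rényi Resolvability

In Sections III and IV, all codes are binary and $\epsilon\in(0,1/2)$.

### A. Asymptotics

Define

$$E_q(R):=\begin{cases}[1-H_q(\epsilon)-R]^+,&q\in[1,\infty],\\[2pt] \displaystyle\max_{\lambda\in[0,1]}\lambda\Big(1-H_{\frac q{q+\lambda(1-q)}}(\epsilon)-R\Big),&q\in(0,1),\end{cases}$$

$$\hat E(R):=\sup_{\lambda\ge0}\lambda\Big(1-H_{\frac1{1+\lambda}}(\epsilon)-R\Big).$$

By [6, Corollary 2], the smallest limit of $\frac1nD_q(Q_{C,\epsilon}\|U)$ over codes of rate $R$ is $E_q(R)$. For every $q\in[1,\infty]$, the smallest limit of $\frac1nD_q(U\|Q_{C,\epsilon})$ is $\hat E(R)$. The next theorem, proved in Appendix E, shows that one sequence of RM codes attains all of these values.

**Theorem 3 (Rényi Resolvability of RM Codes).** *Let $C_m=\mathrm{RM}(r_m,m)$ have rates tending to $R\in(0,1)$, and let $n=2^m$. For every $\epsilon\in(0,1/2)$:*

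1. *For $q\in(0,\infty]$, $\ \frac1nD_q(Q_{C_m,\epsilon}\|U)\to E_q(R)$.*
2. *For $q\in[1,\infty]$, $\ \frac1nD_q(U\|Q_{C_m,\epsilon})\to\hat E(R)$.*

Table I separates the known cases from the new ones. The order $q=0$ is trivial, since $Q_{C,\epsilon}$ has full support.

**Table I.** Optimality of RM codes under the normalized divergence $\frac1nD_q(Q_{C,\epsilon}\|U)$.

| Order | Result |
|---|---|
| $q\in(0,1]$ | Consequence of Reeves–Pfister [8] |
| $q\in\{2,3,\dots\}\cup\{\infty\}$ | Samorodnitsky [4], [13]; Pathegama–Barg [5] |
| Other $q\in(2,\infty)$ | Consequence of Abawonse–Hązła–O'Donnell [14] |
| $q\in[-\infty,0)\cup(1,2)$ | Theorem 3 |

### B. Resolvability Rates

Locating the zeros of $E_q$ and $\hat E$ shows that RM codes have the optimal thresholds of [6, Corollary 3].

**Corollary 2 (Resolvability Rates).** *For $q\in(1,\infty]$, the limit in Statement 1 of Theorem 3 is zero if and only if $R\ge1-H_q(\epsilon)$. Every other limit in Theorem 3 is zero if and only if $R\ge1-H(\epsilon)$.*

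### C. Comparison of Orders

For $q\in(1,\infty]$, define $\epsilon_q\in(0,1/2)$ by

$$H(\epsilon_q)=H_q(\epsilon).\tag{3}$$

The following theorem is proved in Appendix D.

**Theorem 4 (Comparison of Orders).** *For every $n$, every linear code $C\subseteq\mathbb F_2^n$ and every $q\in(1,\infty]$,*

$$D_q(Q_{C,\epsilon}\|U)\le D(Q_{C,\epsilon_q}\|U).\tag{4}$$

*Remark 3.* Equality holds for $C=\{0\}$, so $\epsilon_q$ cannot be increased. For $q\ge2$, (4) follows from [13], [14] and Mrs. Gerber's lemma [22]. The range $q\in(1,2)$ is new.

*Remark 4.* Since (4) has no error term, it also applies to unnormalized divergences. Linear codes whose relative entropy vanishes on the BSC with crossover probability $\epsilon_q$ have vanishing $D_q$ at crossover probability $\epsilon$. By (3), optimal rates correspond to optimal rates.

## IV. $q$-Stability and Anti-contractivity

Let $Tf(y):=\mathbb Ef(y\oplus Z)$ with $Z\sim\mathrm{Bern}(\epsilon)^{\otimes n}$. Let $\|f\|_q:=(\mathbb E_Uf^q)^{1/q}$, extended by continuity to $q\in\{0,\pm\infty\}$. The $q$-stability of a set $C$ is $\|T\mathbf 1_C\|_q$. The anti-contractivity inequalities [6, Corollary 5] state that, for all $f\ge0$,

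$$\|Tf\|_q\ge2^{-nH_q(\epsilon)/p'}\|f\|_p\qquad(1<p\le q),\tag{5}$$

$$\|Tf\|_q\le2^{-nH_p(\epsilon)/p'}\|f\|_p\qquad(0<p<1,\ q\le p).\tag{6}$$

In [6], their sharpness is shown with random sets. The following is proved in Appendix F.

**Corollary 3 (Explicit Extremizers).** *Let $C_m$ be as in Theorem 3. The following hold up to factors $2^{o(n)}$.*

1. *Among all sets of size $|C_m|$, the set $C_m$ minimizes the $q$-stability for every $q\in(1,\infty]$ and maximizes it for every $q\in[-\infty,1)$.*
2. *If $R=1-H_q(\epsilon)$, then $\mathbf 1_{C_m}$ attains equality in (5).*
3. *If $R=1-H(\hat\epsilon)$ with $\hat\epsilon=\frac{\epsilon^p}{\epsilon^p+(1-\epsilon)^p}$, then $\mathbf 1_{C_m}$ attains equality in (6).*

## V. Conclusion and Future Work

At constant rates, RM codes are asymptotically optimal covering codes, and they are optimal for normalized Rényi resolvability of every order on the BSC. Three questions are not settled here.

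First, Theorem 1 has an additive error. It does not give the leading term of the covering radius when the rate tends to one quickly, or the second-order term when the degree is fixed. Second, Theorem 3 concerns normalized divergences. We do not know whether $D_\infty(U\|Q_{C_m,\epsilon})$ itself tends to zero for all $R>1-H(\epsilon)$. Third, our proof gives no efficient algorithm for finding the approximating polynomial.

## Appendix A: Useful Lemmas

### A. Average-Case Lemmas

Let $Z$ have independent coordinates in $\mathbb A$, each equal to $0$ with probability $1-\epsilon$ and otherwise uniform on $\mathbb A\setminus\{0\}$. The channel $Y=X+Z$ has capacity $c_A(\epsilon)\log A$. The next proof is the nesting argument of Reeves and Pfister [10], [11], written for the alphabet $\mathbb A$ with the error term that we need.

**Lemma 1.** *There is a constant $K_1=K_1(b,t)$ with the following property. Put $\eta_m:=K_1\log m/\sqrt m$. Let $m\ge2$, $\epsilon\in(0,1-1/A)$ and $R(d,m)\ge c_A(\epsilon)+\eta_m$. If $X$ is uniform on $\mathrm{RM}_t(d,m)$, then*

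$$D(P_Y\|U)\le n\log\Big(1+\frac{A-1}m\Big).$$

*Proof.* Keep $d\ge0$ and $\epsilon$ fixed, and let the number of variables $l\ge1$ vary. For $X$ uniform on $\mathrm{RM}_t(d,l)$ and a linear subspace $V\subseteq\mathbb F^l$, define

$$\pi_V(g):=\mathbb P(X_0=g\mid Y_{V\setminus\{0\}}),\qquad\Psi_V(g):=\pi_V(X_0+g),\qquad g\in\mathbb A.$$

We drop the subscript when $V=\mathbb F^l$. By linearity of the code,

$$\Psi_V(g)\ \propto\sum_{c:\,c_0=g}\ \prod_{x\in V\setminus\{0\}}P_Z(Z_x-c_x),$$

where $c$ ranges over codewords. So $\Psi_V$ depends only on $Z_{V\setminus\{0\}}$. Put $a_l:=\mathbb E\|\pi\|^2$, with the Euclidean norm on $\mathbb R^{\mathbb A}$.

Let $l\ge2$ and let $V$ be a hyperplane. The restriction of $X$ to $V$ is uniform on a copy of $\mathrm{RM}_t(d,l-1)$, and $\pi_V$ is a conditional expectation of $\pi$. Hence

$$\mathbb E\|\Psi-\Psi_V\|^2=\mathbb E\|\pi-\pi_V\|^2=a_l-a_{l-1}.$$

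Let $\Psi=\sum_S\Psi^{(S)}$ be the orthogonal (Efron–Stein) decomposition [23, Ch. 8] in the independent variables $Z_x$, $x\ne0$. The left side above is at least $\sum_{S\not\subseteq V}\mathbb E\|\Psi^{(S)}\|^2$. A uniformly random hyperplane contains a given nonempty $S$ with probability at most $1/2$. Averaging over $V$ gives

$$a_l-a_{l-1}\ge\tfrac12\big(a_l-\|\mathbb E\Psi\|^2\big).\tag{7}$$

We have $\mathbb E\Psi(0)=\mathbb E\pi(X_0)=a_l$. The group $\mathrm{GL}_t(\mathbb F)$ preserves the code and the noise law, and it is transitive on $\mathbb A\setminus\{0\}$. Therefore $\mathbb E\Psi(g)=(1-a_l)/(A-1)$ for $g\ne0$. In terms of $\theta_l:=(Aa_l-1)/(A-1)\in[0,1)$, inequality (7) reads $\theta_l-\theta_{l-1}\ge\frac12\theta_l(1-\theta_l)$. Consequently

$$\frac{\theta_{l-1}}{1-\theta_{l-1}}\le\frac{1+\theta_l}{2+\theta_l}\cdot\frac{\theta_l}{1-\theta_l}\le\frac23\cdot\frac{\theta_l}{1-\theta_l}.\tag{8}$$

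Suppose that $\theta_m>1/m$, and take $l=m+\lceil2\log m/\log(3/2)\rceil$. By (8), $1-a_l\le1-\theta_l\le1/m$. A sample from $\pi$ differs from $X_0$ with probability $1-a_l$. Fano's inequality and translation invariance then give $H(X_x|Y)\le H(1/m)+(\log A)/m$ for every $x\in\mathbb F^l$. From $H(X)=I(X;Y)+H(X|Y)$ we get

$$R(d,l)\le c_A(\epsilon)+O(\log m/m).$$

By (1), $R(d,m)\le c_A(\epsilon)+O(\log m/\sqrt m)$, with a constant depending only on $b$ and $t$. This contradicts the hypothesis if $K_1$ is large enough.

Hence $\theta_m\le1/m$. Now take $l=m$. Each $Y_x$ is uniform, so the chain rule, translation invariance, data processing and Jensen's inequality give

$$D(P_Y\|U)\le nI(X_0;Y_{\mathbb F^m\setminus\{0\}})\le n\log(Aa_m)=n\log(1+(A-1)\theta_m).\qquad\blacksquare$$

**Lemma 2.** *For all $m\ge2$ and all integers $d$,*

$$\operatorname{avg}_t(d,m)\le\delta_A\big(R(d,m)-\eta_m\big)+\sqrt{A/m}.$$

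*Proof.* If $R(d,m)\le\eta_m$, the claim follows from $\operatorname{avg}_t\le1-1/A$. Otherwise apply Lemma 1 with $\epsilon=\delta_A(R(d,m)-\eta_m)$. The mean distance from $Y=X+Z$ to the code is at most $\epsilon$. By Marton's inequality [24], $Y$ can be coupled with a uniform word so that their mean normalized distance is at most $\sqrt{D(P_Y\|U)\ln2/(2n)}\le\sqrt{A/m}$. The triangle inequality completes the proof. $\blacksquare$

### B. Two-Point Inequalities

The next lemma is the key to the orders between one and two. The noise $Z$ in it may depend on $B$.

**Lemma 3.** *Let $q\in(1,2]$. Let $(B,Z)$ be any pair of random bits, and let $Z'\sim\mathrm{Bern}(\epsilon_q)$ be independent of $B$. Then*

$$H(B\oplus Z')\le H(B\oplus Z)+q'D(P_{Z|B}\|\mathrm{Bern}(\epsilon)|P_B).$$

*Proof.* In this proof, entropies and divergences are in nats. After flipping $B$ if necessary, $v:=\mathbb E(-1)^B\in[0,1]$. Put

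$$\beta:=1/q'\in(0,\tfrac12],\qquad\rho:=1-2\epsilon,\qquad\kappa:=1-\rho^2,\qquad\sigma:=1-2\epsilon_q,$$

$$J(x):=\ln2-H\Big(\frac{1-x}2\Big)=\sup_\lambda\{\lambda x-\ln\cosh\lambda\}.$$

Define three functions of $\lambda$:

$$\Lambda:=1+\kappa\sinh^2\beta\lambda,\qquad\mu:=\frac1\beta\operatorname{artanh}(\rho\tanh\beta\lambda),\qquad\psi:=\ln\cosh\lambda-\frac{\ln\Lambda}{2\beta}.$$

*Step 1: reduction to a scalar inequality.* For $i\in\{0,1\}$, the Gibbs variational inequality gives

$$\lambda\,\mathbb E[(-1)^{B\oplus Z}|B=i]-q'D(P_{Z|B=i}\|\mathrm{Bern}(\epsilon))\le\frac1\beta\ln\big(\cosh\beta\lambda+(-1)^i\rho\sinh\beta\lambda\big).$$

Average over $i$, subtract $\ln\cosh\lambda$, and take the supremum over $\lambda$. Since $\mu$ is odd and $\psi$ is even, this yields

$$\ln2-H(B\oplus Z)-q'D(P_{Z|B}\|\mathrm{Bern}(\epsilon)|P_B)\le d(v):=\sup_{\lambda\ge0}\{v\mu(\lambda)-\psi(\lambda)\}.$$

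Hölder's inequality gives

$$(1-\epsilon)e^{\beta\lambda}+\epsilon e^{-\beta\lambda}\le(\epsilon^q+(1-\epsilon)^q)^{1/q}(2\cosh\lambda)^\beta,$$

with equality for some $\lambda>0$. So $d(1)=\ln2-H_q(\epsilon)=J(\sigma)$. As $\ln2-H(B\oplus Z')=J(\sigma v)$, it remains to show that

$$d(v)\le J(\sigma v),\qquad v\in[0,1].\tag{9}$$

*Step 2: a differential inequality.* Let $\lambda>0$. Differentiation gives $\mu'=\rho/\Lambda$ and $\psi'=w/\Lambda$, where

$$w:=\Lambda\tanh\lambda-\kappa\sinh\beta\lambda\cosh\beta\lambda=\tanh\lambda\left(1-\frac\kappa2+\frac\kappa2\cdot\frac{\sinh((1-2\beta)\lambda)}{\sinh\lambda}\right).\tag{10}$$

Since $0\le1-2\beta<1$, the last factor is positive and nonincreasing. Also $\mu\le\rho\lambda$. Thus

$$\psi'>0,\qquad\frac{w'}w\le\frac1{\sinh\lambda\cosh\lambda},\qquad0<\frac\mu{\mu'}\le\lambda\Lambda.$$

Define $\tau=\tau(\lambda)\in(0,\lambda]$ by $\ln\cosh\tau=\psi$. Because $2\beta\le1$, we have $\cosh\tau\le\cosh\lambda/\Lambda$. Therefore

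$$\frac\mu{\mu'}\cdot\frac{w'}w\le\frac\lambda{\sinh\lambda}\cdot\frac\Lambda{\cosh\lambda}\le\frac\tau{\sinh\tau\cosh\tau}.$$

Using $\tau'\tanh\tau=\psi'$, we obtain

$$\Big(\frac{\mu w}\rho\Big)'=\psi'\Big(1+\frac{\mu w'}{\mu'w}\Big)\le\psi'\Big(1+\frac\tau{\sinh\tau\cosh\tau}\Big)=(\tau\tanh\tau)'.$$

Integrating from $0$ gives

$$\mu w/\rho\le\tau\tanh\tau.\tag{11}$$

*Step 3: proof of (9).* Since $\psi\ge0$, $d(0)=0$. Let $v\in(0,1]$. The derivative of $v\mu-\psi$ in $\lambda$ is $\mu'(v-w/\rho)$. By (10), $w/\rho$ tends to $0$ as $\lambda\to0$, and to $(1+\rho^2)/(2\rho)>1$ as $\lambda\to\infty$. So $d(v)>0$, and the supremum is attained at some $\lambda\in(0,\infty)$ with $w/\rho=v$. At this point (11) gives

$$d(v)=v\mu-\psi\le\tau\tanh\tau-\ln\cosh\tau=J(\tanh\tau).$$

Define $\varphi(v)\in(0,1)$ by $J(\varphi(v))=d(v)$. Then $\varphi\le\tanh\tau$. Since $J'=\operatorname{artanh}$,

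$$\varphi J'(\varphi)=J(\varphi)+\ln\cosh(\operatorname{artanh}\varphi)\le d(v)+\psi=v\mu.$$

The function $d$ is Lipschitz because $\mu$ is bounded, so $\varphi$ is locally Lipschitz on $(0,1]$. Wherever $d$ is differentiable, $\mu=d'(v)=J'(\varphi)\varphi'$. Hence $\varphi\le v\varphi'$ almost everywhere, and $\varphi(v)/v$ is nondecreasing. It follows that $\varphi(v)\le v\varphi(1)=\sigma v$, which is (9). $\blacksquare$

The last lemma is due to Samorodnitsky [13] for integer $q$ and to Abawonse, Hązła and O'Donnell [14] for real $q$. We include a proof for completeness.

**Lemma 4.** *Let $q\in[2,\infty)$ and $L(u):=\ln\frac{(1+u)^q+(1-u)^q}2$. Then $L(\rho u)\le\frac{L(\rho)}{L(1)}L(u)$ for all $\rho,u\in[0,1]$.*

*Proof.* It suffices that $uL'/L$ be nonincreasing on $(0,1)$, since then $L(\rho u)/L(u)$ is nondecreasing in $u$. By the monotone form of l'Hôpital's rule, it suffices that $(uL')'/L'$ be nonincreasing. With $u=\tanh a$, this ratio equals $(1+M(a))/2$, where

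$$M(a):=q\,\frac{\cosh((q-2)a)}{\cosh qa}+(q-1)\frac{\sinh((3-q)a)}{\sinh((q-1)a)}.$$

For $q\in[2,3]$, both terms are nonincreasing.

For $q\ge3$, put $F:=(q-1)\coth((q-1)a)$, $G:=q\tanh qa$ and $E:=2\coth2a$. Then $M=\cosh2a+(F-G)\sinh2a$ and

$$-\frac{M'}{\sinh2a}=2q-3+(F-G)(F+G-E).$$

Here $F\ge E>2$, so the right side is positive if $F\ge G$. Otherwise $q-1<F<G<q$, and

$$(G-F)(F+G-E)\le(G-1)^2-(F-1)^2\le2q-3.$$

In both cases $M'\le0$. $\blacksquare$

## Appendix B: Proof of Theorem 2

### A. Block Decomposition

Write $\mathbb F=\{\alpha_0,\dots,\alpha_{b-1}\}$. Order the indices $a\in\{0,\dots,b-1\}^k$ coordinatewise. Put $|a|:=\sum_ia_i$ and $z_a:=(\alpha_{a_1},\dots,\alpha_{a_k})$. The Newton polynomial

$$N_a(z):=\prod_{i=1}^k\prod_{j<a_i}\frac{z_i-\alpha_j}{\alpha_{a_i}-\alpha_j}$$

has degree $|a|$. It satisfies $N_a(z_a)=1$, and $N_{a'}(z_a)\ne0$ exactly when $a'\le a$.

Let $V_d:=\mathrm{RM}_t(d,m-k)$. For any choice of $u_a\in V_{r-|a|}$, the function

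$$c(z,x):=\sum_aN_a(z)u_a(x),\qquad(z,x)\in\mathbb F^k\times\mathbb F^{m-k},$$

belongs to $\mathrm{RM}_t(r,m)$.

### B. Construction of a Codeword

Fix an arbitrary $y:\mathbb F^m\to\mathbb A$, and put $y_a:=y(z_a,\cdot)$. Draw independent dithers $\xi_a$, each uniform on $V_{r-|a|}$. In order of increasing $|a|$, define

$$w_a:=y_a-\sum_{a'<a}N_{a'}(z_a)u_{a'}-\xi_a,\qquad u_a:=\xi_a+\hat u_a,$$

where $\hat u_a$ is a nearest point to $w_a$ in $V_{r-|a|-1}$. Ties are broken by a fixed rule. Then $y_a-c(z_a,\cdot)=w_a-\hat u_a$, and so

$$\operatorname{dist}(y,c)=b^{-k}\sum_a\operatorname{dist}(w_a,V_{r-|a|-1}).\tag{12}$$

**Claim 1.** *For each $a$, the word $w_a$ is uniform on the coset $y_a+V_r$.*

*Proof.* For $0\le j\le|a|$, let

$$\omega_j:=y_a-\sum_{a'\le a,\ |a'|<j}N_{a'}(z_a)u_{a'},\qquad\zeta_j:=\sum_{a'\le a,\ |a'|=j}N_{a'}(z_a)\xi_{a'}.$$

The sum defining $\zeta_j$ is nonempty and has nonzero coefficients, so $\zeta_j$ is uniform on $V_{r-j}$. The word $\omega_j$ depends only on the dithers $\xi_{a'}$ with $|a'|<j$, so it is independent of $\zeta_j$.

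We show by induction on $j$ that $\omega_j-\zeta_j$ is uniform on $y_a+V_r$. For $j=0$ it equals $y_a-\xi_0$. Assume the statement for some $j<|a|$. When $|a'|=j$ we have $u_{a'}-\xi_{a'}\in V_{r-j-1}$, and therefore

$$\omega_{j+1}\equiv\omega_j-\zeta_j\pmod{V_{r-j-1}}.$$

Thus $\omega_{j+1}+V_{r-j-1}$ is uniform among the cosets of $V_{r-j-1}$ contained in $y_a+V_r$. Subtracting the independent uniform element $\zeta_{j+1}$ of $V_{r-j-1}$ gives a uniform element of $y_a+V_r$. This completes the induction. The claim follows because $w_a=\omega_{|a|}-\zeta_{|a|}$. $\blacksquare$

### C. Expected Distance

Fix an information set of $\mathrm{RM}(r,m-k)$, that is, a set of coordinates on which restriction is a bijection. Restriction to it is also a bijection on $V_r$. The set contains a fraction $R(r,m-k)$ of the coordinates.

Let $e$ be an independent word that is zero on this set and uniform elsewhere. By Claim 1, $w_a+e$ is uniform over all functions $\mathbb F^{m-k}\to\mathbb A$. By the triangle inequality,

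$$\mathbb E\operatorname{dist}(w_a,V_{r-|a|-1})\le\operatorname{avg}_t(r-|a|-1,m-k)+1-R(r,m-k).$$

For uniform $a$, $|a|$ has the law of $S_k$. Taking expectations in (12) therefore bounds $\mathbb E\operatorname{dist}(y,c)$ by the right side of (2). No independence between blocks is needed. Some realization of $c$ meets this bound, and $y$ was arbitrary. $\blacksquare$

## Appendix C: Proof of Theorem 1

*Lower bound.* A ball of normalized radius $x\le1-1/A$ has at most $A^{n(1-c_A(x))}$ elements. If the balls around the $A^{nR(r,m)}$ codewords cover the space, then $c_A(x)\le R(r,m)$. Hence $\operatorname{cov}_t(r,m)\ge\delta_A(R(r,m))$ for all $r$ and $m$.

*Upper bound in Statement 1.* Write $R=R(r,m)$. Implied constants depend only on $b,t,\gamma$, and we may assume that $m$ is large. Apply Theorem 2 with $k:=\lceil\sqrt m\log m\rceil$. Put $m':=m-k$ and $\nu:=(b-1)/2$.

Since $\mathbb P(S_m\le r)\ge\gamma$, Chebyshev's inequality gives $r\ge\nu m-O(\sqrt m)$. By Hoeffding's inequality,

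$$1-R(r,m')\le\mathbb P\big(S_{m'}-\nu m'>\nu k-O(\sqrt m)\big)=O(1/m).$$

Let $\tilde R:=R(r-1-S_k,m')-\eta_{m'}$. Theorem 2 and Lemma 2 yield

$$\operatorname{cov}_t(r,m)\le\mathbb E\,\delta_A(\tilde R)+O(m^{-1/2}).\tag{13}$$

Since $S_m$ is the sum of independent copies of $S_k$ and $S_{m'}$, we have $\mathbb E\tilde R=R(r-1,m)-\eta_{m'}$. By (1),

$$\mathbb E\tilde R-R=O\Big(\frac{\log m}{\sqrt m}\Big),\qquad\operatorname{Var}\tilde R\le\frac{K_0^2}{m'}\operatorname{Var}S_k=O\Big(\frac{\log m}{\sqrt m}\Big).$$

The function $\delta_A$ is bounded, and it is smooth on $[\gamma/2,1-\gamma/2]$. Therefore, uniformly for $x\le1$,

$$\delta_A(x)\le\delta_A(R)+\delta_A'(R)(x-R)+O\big((x-R)^2\big).$$

Set $x=\tilde R$, take expectations, and substitute in (13). This proves Statement 1.

*Statement 2.* Fix a small $\gamma$. Statement 1 handles rates in $[\gamma,1-\gamma]$. If $R(r,m)<\gamma$, then $\delta_A(\gamma)\le\delta_A(R(r,m))\le\operatorname{cov}_t(r,m)\le1-1/A$, because the code contains the constants. If $R(r,m)>1-\gamma$, then by (1) and for large $m$ the code has an RM subcode with rate in $[1-2\gamma,1-\gamma]$. So $\operatorname{cov}_t(r,m)\le\delta_A(1-2\gamma)+o(1)$. Letting $\gamma\to0$ finishes the proof. $\blacksquare$

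## Appendix D: Proof of Theorem 4

Let $\mathcal G:=\mathbb F_2^n/C$. Let $g_j\in\mathcal G$ be the class of the $j$-th unit vector, and put $s(z):=\sum_jz_jg_j$. Let $Z\sim\mathrm{Bern}(\epsilon)^{\otimes n}$ and $Z'\sim\mathrm{Bern}(\epsilon_q)^{\otimes n}$. The output distribution is constant on cosets of $C$, so $D_q(Q_{C,\epsilon}\|U)=\log|\mathcal G|-H_q(s(Z))$. Thus (4) is equivalent to

$$H(s(Z'))\le H_q(s(Z)).\tag{14}$$

As in [13] and [22], we change one coordinate at a time. For $g\ne0$, fix a complement of $\{0,g\}$ in $\mathcal G$. A random element $V$ of $\mathcal G$ then becomes a pair $(\bar V,B)$, and adding $g$ flips the bit $B$.

### A. Case of $q\in(1,2]$

Let $\tilde Z$ be independent of $Z'$, with $P_{\tilde Z}(z)\propto P_Z(z)P_{s(Z)}(s(z))^{q-1}$. Then $P_{s(\tilde Z)}\propto P_{s(Z)}^q$, and direct substitution gives

$$H_q(s(Z))=H(s(\tilde Z))+q'D(P_{\tilde Z}\|P_Z).\tag{15}$$

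Put $V_j:=\sum_{i<j}\tilde Z_ig_i+\sum_{i>j}Z_i'g_i$. By telescoping,

$$H(s(Z'))-H(s(\tilde Z))=\sum_{j=1}^n\big[H(V_j+Z_j'g_j)-H(V_j+\tilde Z_jg_j)\big].$$

The $j$-th term is zero if $g_j=0$. Otherwise write $V_j=(\bar V,B)$, and apply Lemma 3 conditionally on $\bar V$. The term equals

$$\begin{aligned}H(B\oplus Z_j'|\bar V)-H(B\oplus\tilde Z_j|\bar V)&\le q'D(P_{\tilde Z_j|V_j}\|\mathrm{Bern}(\epsilon)|P_{V_j})\\&\le q'D(P_{\tilde Z_j|\tilde Z^{j-1}}\|\mathrm{Bern}(\epsilon)|P_{\tilde Z^{j-1}}),\end{aligned}$$

where $\tilde Z^{j-1}:=(\tilde Z_1,\dots,\tilde Z_{j-1})$. The second inequality uses convexity and the Markov chain $V_j-\tilde Z^{j-1}-\tilde Z_j$. By the chain rule, these bounds sum to $q'D(P_{\tilde Z}\|P_Z)$. Together with (15), this proves (14).

### B. Case of $q\in[2,\infty]$

The case $q=\infty$ follows by continuity, so let $q<\infty$. With $L$ as in Lemma 4 and $\rho=1-2\epsilon$, put $\lambda:=L(\rho)/L(1)=1-H_q(\epsilon)$. Let $V$ be a random element of $\mathcal G$ and $W$ a uniform bit, with $V,W,Z_j,Z_j'$ independent. We claim that

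$$H_q(V+Z_jg_j)\ge\lambda H_q(V)+(1-\lambda)H_q(V+Wg_j),\tag{16}$$

$$H(V+Z_j'g_j)\le\lambda H(V)+(1-\lambda)H(V+Wg_j).\tag{17}$$

Both are trivial if $g_j=0$. Otherwise write $V=(\bar V,B)$, and set $u_x:=|\mathbb E[(-1)^B|\bar V=x]|$ and $\omega_x:=2^{1-q}\mathbb P(\bar V=x)^q$. Lemma 4 and Hölder's inequality give

$$\sum_x\omega_xe^{L(\rho u_x)}\le\Big(\sum_x\omega_xe^{L(u_x)}\Big)^\lambda\Big(\sum_x\omega_x\Big)^{1-\lambda},$$

which is (16). By Mrs. Gerber's lemma [22], $H(B\oplus Z_j')$ is a convex function of $H(B)$. Its endpoint values are $1-\lambda$ and $1$, so it is at most $\lambda H(B)+1-\lambda$. Applying this conditionally on $\bar V$ gives (17).

Let $\mathcal E$ contain each index independently with probability $1-\lambda$, and let $W_1,\dots,W_n$ be independent uniform bits. Applying (16) and (17) to each coordinate in turn yields

$$H_q(s(Z))\ge\mathbb E_{\mathcal E}H_q\Big(\sum_{j\in\mathcal E}W_jg_j\Big)=\mathbb E_{\mathcal E}H\Big(\sum_{j\in\mathcal E}W_jg_j\Big)\ge H(s(Z')).$$

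The middle equality holds because, for fixed $\mathcal E$, the sum is uniform on a subspace. $\blacksquare$

## Appendix E: Proof of Theorem 3

For any code $C$, let $f:=2^nQ_{C,\epsilon}$. Then

$$\log\|f\|_q=\begin{cases}D_q(Q_{C,\epsilon}\|U)/q',&q>0,\ q\ne1,\\-D_{1-q}(U\|Q_{C,\epsilon}),&q\le0.\end{cases}\tag{18}$$

We use the variational formula [25]

$$D_\alpha(Q\|U)=\min_P\Big\{D(P\|U)+\frac\alpha{1-\alpha}D(P\|Q)\Big\},\qquad\alpha\in(0,1).\tag{19}$$

For one bit, with $\lambda\ge0$, $c>0$ and $\alpha=c/(c+\lambda)$, it gives

$$\min_a\{\lambda(1-H(a))+cD(a\|\epsilon)\}=\lambda(1-H_\alpha(\epsilon)).\tag{20}$$

The minimizer is $a=\epsilon^\alpha/(\epsilon^\alpha+(1-\epsilon)^\alpha)\in[\epsilon,1/2)$.

### A. Lower Bounds

These are known from [6]. We recall a short proof valid for every code of size $2^{nR}$.

Write $f=2^{-nR}\sum_{x\in C}f_x$, where $f_x$ is the output density for the input $x$. We have $(\sum f_x)^\alpha\ge\sum f_x^\alpha$ for $\alpha>1$, and the reverse for $\alpha\in(0,1)$. In both cases

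$$D_\alpha(Q_{C,\epsilon}\|U)\ge n(1-H_\alpha(\epsilon)-R).$$

With nonnegativity and continuity in $\alpha$, this gives $D_q(Q_{C,\epsilon}\|U)\ge nE_q(R)$ for $q\in[1,\infty]$.

For $q<1$, combine the last display with (18) and $\|f\|_q\le\|f\|_\alpha$ for $q\le\alpha$. For $q\in(0,1)$, the choice $\alpha=q/(q+\lambda(1-q))$ gives $D_q(Q_{C,\epsilon}\|U)\ge nE_q(R)$. For $q=0$, the choice $\alpha=1/(1+\lambda)$ gives $D(U\|Q_{C,\epsilon})\ge n\hat E(R)$. The functions $E_q$ and $\hat E$ are finite and convex on $(0,1)$, hence continuous, so the bounds pass to the limit.

### B. Upper Bound in Statement 1

*Case of $q=1$.* Take any $R'\in(\max\{R,1-H(\epsilon)\},1)$ and RM codes $C_m'\supseteq C_m$ with rates tending to $R'$. The distribution $Q_{C_m',\epsilon}$ is a uniform mixture of $|C_m'|/|C_m|$ translates of $Q_{C_m,\epsilon}$. Hence

$$D(Q_{C_m,\epsilon}\|U)\le D(Q_{C_m',\epsilon}\|U)+\log\frac{|C_m'|}{|C_m|}=n(R'-R)+o(n),$$

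where we used Lemma 1. Letting $R'$ decrease gives the bound $[1-H(\epsilon)-R]^+$.

*Case of $q>1$.* Apply Theorem 4, and then the case $q=1$ with $\epsilon_q$ in place of $\epsilon$.

*Case of $q\in(0,1)$.* Put $c:=q/(1-q)$, and take $P=Q_{C_m,a}$ in (19), with $a\in[\epsilon,1/2]$. By data processing, $D(Q_{C_m,a}\|Q_{C_m,\epsilon})\le nD(a\|\epsilon)$. The case $q=1$, which is trivial for $a=1/2$, then gives

$$\limsup_{m\to\infty}\frac1nD_q(Q_{C_m,\epsilon}\|U)\le\min_{a\in[\epsilon,1/2]}\max_{\lambda\in[0,1]}\{\lambda(1-H(a)-R)+cD(a\|\epsilon)\}.$$

The objective is convex in $a$ and linear in $\lambda$. By the minimax theorem and (20), the right side equals $E_q(R)$.

### C. Upper Bound in Statement 2

By monotonicity in the order, it suffices to bound $D_\infty(U\|Q_{C_m,\epsilon})=-\log\min_yf(y)$.

First let $R<1-H(\epsilon)$, so that $\delta:=\delta(R)\in(\epsilon,1/2)$. By Theorem 1, every $y$ has a codeword within normalized distance $\delta+o(1)$. That codeword alone gives

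$$\min_yf(y)\ge2^{n(1-R)-o(n)}\epsilon^{n\delta}(1-\epsilon)^{n(1-\delta)}=2^{-nD(\delta\|\epsilon)-o(n)}.\tag{21}$$

For $c=1$ and a suitable $\lambda>0$, the minimizer in (20) is $\delta$. For this $\lambda$,

$$D(\delta\|\epsilon)=\lambda\big(1-H_{1/(1+\lambda)}(\epsilon)-R\big)\le\hat E(R),$$

as required.

Now let $R\ge1-H(\epsilon)$. Take RM subcodes $C_m'\subseteq C_m$ with rates tending to $R'\in(0,1-H(\epsilon))$. Since $Q_{C_m,\epsilon}$ is a mixture of translates of $Q_{C_m',\epsilon}$, its minimum is no smaller. By (21),

$$\limsup_{m\to\infty}\frac1nD_\infty(U\|Q_{C_m,\epsilon})\le D(\delta(R')\|\epsilon).$$

The right side tends to $0=\hat E(R)$ as $R'\uparrow1-H(\epsilon)$. $\blacksquare$

## Appendix F: Proof of Corollary 3

For a set $C$, put $f_0:=2^n\mathbf 1_C/|C|$, so that $Tf_0=2^nQ_{C,\epsilon}$. Statement 1 follows from (18), Theorem 3, and the lower bounds in Appendix E, which hold for every set.

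For $C=C_m$ we have $\frac1n\log\|f_0\|_p\to(1-R)/p'$. In Statement 2 this limit is $H_q(\epsilon)/p'$, while $\log\|Tf_0\|_q=o(n)$ by Theorem 3. This matches (5).

In Statement 3 we have $\delta(R)=\hat\epsilon$, and (21) gives

$$\liminf_{m\to\infty}\frac1n\log\frac{\|Tf_0\|_q}{\|f_0\|_p}\ge-D(\hat\epsilon\|\epsilon)-\frac{H(\hat\epsilon)}{p'}=-\frac{H_p(\epsilon)}{p'}.$$

The last equality is (20) with $c=1$ and $\lambda=-1/p'$. This matches (6). $\blacksquare$
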